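\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}

\title[Growth of stability indices]{The growth of stability indices for varieties of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bar r_n$ be the least integer such that the $m$-th log canonical map of every smooth $n$-dimensional variety of log general type is birational for all $m\geqslant \bar r_n$. We prove that $\bar r_{n+1}=\bar r_n^{\,2+o(1)}$. This gives the logarithmic form of a conjecture of Lacini in all large dimensions. We also show that one constant governs the growth of these indices and the decay of the minimal volumes, both for smooth varieties and for orbifolds.
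\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hacon--M$^{\text c}$Kernan, Takayama and Tsuji \cite{HM,Tak,Tsu}, there is a least integer $r_n$ such that $|mK_X|$ is birational for all $m\geqslant r_n$ and all smooth projective $n$-folds $X$ of general type. Their proofs do not show how $r_n$ depends on $n$. Lacini \cite[Conjecture 1.4]{Lac} conjectured that
\[
r_{n+1}\geqslant (n+1)r_n+2 ,
\]
and it is not even known that the sequence is strictly increasing (see \cite{CL}). The difficulty is that the extremal varieties are unknown, and taking a product with a curve gains nothing.

We answer the question of growth for smooth varieties that are not required to be complete. Write such a variety as $X\setminus B$, with $X$ smooth and projective and $B$ a simple normal crossing divisor. It is of log general type if $K_X+B$ is big. Let $\bar r_n$ be the least integer such that $|m(K_X+B)|$ is birational for all $m\geqslant\bar r_n$ and all such $n$-folds, and let $\bar v_n$ be the infimum of their volumes $\vol(K_X+B)$.

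\begin{theorem}\label{thm1}
We have $\bar r_{n+1}=\bar r_n^{\,2+o(1)}$ as $n\to\infty$. Moreover
\[
\bar r_{n+1}\geqslant (n+1)\bar r_n+2
\]
for every sufficiently large $n$.
\end{theorem}

This follows from a more precise statement. A \emph{standard pair} is a projective log canonical pair $(X,\Delta)$ whose coefficients have the form $1-1/e$, with $e$ a positive integer or $\infty$. Define $R_n$ and $V_n$ in the same way as $\bar r_n$ and $\bar v_n$, using all $n$-dimensional standard pairs of general type and the linear series $|\lfloor m(K_X+\Delta)\rfloor|$. Clearly $r_n\leqslant \bar r_n\leqslant R_n$.

\begin{theorem}\label{thm2}
There is a real number $\gamma>0$ such that
\[
\lim_{n\to\infty}\frac{\log \bar r_n}{2^n}=\lim_{n\to\infty}\frac{\log R_n}{2^n}
=\lim_{n\to\infty}\frac{\log (1/\bar v_n)}{n2^n}=\lim_{n\to\infty}\frac{\log (1/V_n)}{n2^n}=\gamma .
\]
\end{theorem}

Uniform birationality for standard pairs, and the positivity of $V_n$, are due to Hacon, M$^{\text c}$Kernan and Xu \cite{HMX1}. Their bounds are not explicit. In the other direction there are good examples. Let $s_0=2$, $s_{i+1}=s_i(s_i-1)+1$ be Sylvester's sequence. Koll\'ar's pair
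\begin{equation}\label{kollar}
\Big(\PP^n,\ \sum_{i=0}^{n+1}\big(1-\tfrac1{s_i}\big)H_i\Big),
\end{equation}
with $H_i$ general hyperplanes, has volume $(s_{n+2}-1)^{-n}$, and this is conjectured to be $V_n$ (see \cite{Kol1,TW}). Alexeev--Liu \cite{AL}, Totaro--Wang \cite{TW} and Totaro \cite{Tot} found examples of very small volume with no fractional boundary. Koll\'ar's pair shows that
\[
\gamma\geqslant\lim 2^{-n}\log s_{n+2}=1.87\ldots,
\]
and his conjecture predicts equality. Thus Theorem \ref{thm2} proves the predicted law of growth, although it does not identify the constant.

The upper bounds come from the following recursion.

\begin{theorem}\label{thm3}
For every $n\geqslant 1$ we have $R_n\leqslant 2^{22n^2}R_1R_2\cdots R_{n-1}$. In particular $r_n\leqslant R_n\leqslant 2^{132\cdot 2^n}$.
\end{theorem}

We do not prove Lacini's conjecture in its original projective form. Our argument needs examples that grow at the same rate as the upper bound, whereas the projective examples of Esser, Totaro and Wang \cite{ETW} give only $r_n>2^{2^{n/2}}$.

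Here is an outline of the proofs. Let $(X,\Delta)$ be a klt standard pair with $K_X+\Delta$ ample. As in \cite{Lac}, we use the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL} to produce log canonical centers through a very general point. We do this on the canonical cone over $X$, and we keep track of their cost with the successive minima of Ambro and Ito \cite{AI}.

The advantage of the cone is that every center has a boundary at infinity. Adjunction to that boundary shows that a center of dimension $k$ is controlled by $R_{k-1}$, instead of $R_k$. A Gauss map argument then carries the information from the cone back to $X$, and Theorem \ref{thm3} follows. It is an analogue of the product inequalities of Hensley and Pikhurko for lattice simplices \cite{Hen,Pik}. Since all the exponents in the recursion are exactly one, it forces $2^{-n}\log R_n$ to converge.

It also forces the recursion to be nearly an equality. We use this to show that, in infinitely many dimensions, an extremal pair resembles \eqref{kollar} in two respects. After a small enlargement of its boundary, a cyclic cover removes all its fractional coefficients, and some boundary component has a very small pseudo-effective threshold $\eta$.

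The pair $(\PP^1,\frac12p_0+\frac23p_1+p_2)$ is the simplest instance. A cyclic cover of degree six turns it into a punctured elliptic curve, and the threshold of $p_2$ is $1/6$. Starting from any pair with these two properties, we build smooth open varieties in all large dimensions, in such a way that each new dimension squares $\eta$. This shows that open varieties reach the constant $\gamma$, whatever its value is.

\section{Preliminaries}

\subsection{Notation}
We work over $\C$ and follow \cite{KM} for singularities of pairs. For $\Q$-Weil divisors on a normal projective variety, we write $D\preceq D'$ if $D'-D+A$ is $\Q$-linearly equivalent to an effective divisor for every ample $\Q$-divisor $A$. The augmented and restricted base loci are $\mathbf B_+$ and $\mathbf B_-$. If $M$ is big and $E$ is a prime divisor on a smooth projective variety, we set
\[
\eta(M,E)=\sup\{t\geqslant 0\mid M-tE\text{ is big}\}.
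\]
The \emph{index} of a standard pair of general type is the least $r$ such that $|\lfloor m(K_X+\Delta)\rfloor|$ is birational for all $m\geqslant r$. We put $R_0=1$ and $\Pi_n=R_0R_1\cdots R_n$. Products with a curve show that $R_n$ is nondecreasing.

To compute $R_n$ it is enough to consider klt pairs with $K_X+\Delta$ ample. Indeed, take a log resolution and give the exceptional divisors coefficient one. Then lower every coefficient one to $1-1/e$ with $e\gg0$, and pass to the log canonical model \cite{BCHM}. None of these steps decreases the index.

\subsection{Seshadri constants}
Let $L$ be a nef $\Q$-Cartier divisor on a projective variety. We write $\epsilon(L)$ for its Seshadri constant at a very general point. It is at least the Seshadri constant at any smooth point, and $L^k\cdot Y\geqslant\epsilon(L)^k$ for every $k$-dimensional subvariety $Y$ through a very general point. If $|L|$ is free and generically finite, then $\epsilon(L)\geqslant1$. See \cite[Chapter 5]{Laz}.

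\begin{lemma}\label{compare}
Let $p:W\to Z$ be a birational morphism of normal projective varieties, and let $Q$ and $L$ be nef $\Q$-Cartier divisors on $W$ and $Z$ respectively. If $p_*Q\preceq L$, then $\epsilon(Q)\leqslant\epsilon(L)$. In particular, if $D\preceq L$ is a Weil divisor and $|D|$ is generically finite, then $\epsilon(L)\geqslant 1$.
\end{lemma}
\begin{proof}
Let $A$ be an ample $\Q$-divisor. There is $G\sim_\Q p^*(L+A)-Q$ with $p_*G\geqslant0$, and $G\geqslant 0$ by the negativity lemma. A curve through a very general point is not contained in $G$, so $\epsilon(Q)\leqslant\epsilon(L+A)$. Now let $A$ tend to zero. For the last statement, take for $Q$ the moving part of $|D|$ on a resolution.
\end{proof}

\begin{lemma}\label{birational}
Let $Z$ be a normal projective variety of dimension $d$ and $P$ a nef $\Q$-Cartier divisor with $\epsilon(P)>2d$. Then $|K_Z+\lceil P\rceil|$ is birational. In particular, if $(X,\Delta)$ is an $n$-dimensional klt standard pair with $N=K_X+\Delta$ ample, then its index is at most $2n/\epsilon(N)+2$.
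\end{lemma}
\begin{proof}
We may assume that $(Z,\Supp P)$ is log smooth. Blow up two very general points, with exceptional divisors $E_1$ and $E_2$. The divisor $P-dE_1-dE_2$ is the average of two nef and big divisors, so Kawamata--Viehweg vanishing separates the two points. For the second statement, note that $\lfloor mN\rfloor=K_X+\lceil (m-1)N\rceil$, because the coefficients are standard.
\end{proof}

\subsection{Successive minima and tigers}
Let $Z$ be a normal projective variety of dimension $d$, and let $L$ be a big and semiample $\Q$-divisor. Let $B_z(t)$ be the intersection of the supports of all effective $D\sim_\Q L$ with $\mult_zD>t$. For very general $z$ set
\[
a_k=\inf\{t\geqslant0\mid \dim_zB_z(t)\geqslant k\}.
\]
The numbers $a_1\leqslant\dots\leqslant a_d$ are the successive minima of Ambro and Ito, listed in increasing order. They prove in \cite{AI} that these do not depend on $z$, that $a_1=\epsilon(L)$, and that
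\begin{equation}\label{minkowski}
L^d\leqslant d!\,a_1\cdots a_d .
\end{equation}

Let $Y$ be a subvariety through a very general point. We call $Y$ a \emph{center of cost $\lambda$} if there is an effective $\Phi\sim_\Q\lambda L$ such that, near the generic point of $Y$, the pair $(Z,\Phi)$ is lc and has a unique non klt place, whose center is $Y$. The next lemma is an asymptotic form of the construction of intrinsic tigers in \cite[Section 3]{Lac}.

\begin{lemma}\label{tigers}
Suppose that $a_{k+1}>4a_k$. Then through a very general point of $Z$ there passes a $k$-dimensional subvariety $Y$ such that:
\begin{enumerate}
\item $\mult_YD\geqslant a_{k+1}/2$ for some effective $D\sim_\Q L$.
\item $Y$ is a center of cost at most $3d/a_{k+1}$.
\item $\epsilon(L|_Y)=a_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose rational numbers $s,t$ with $a_k<s<\frac14a_{k+1}$ and $\frac34a_{k+1}<t<a_{k+1}$. The sets $B_z(s)\subseteq B_z(t)$ both have dimension $k$ at $z$. Hence they have a common $k$-dimensional component $Y$ through $z$.

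Let $D\sim_\Q L$ be effective with $\mult_zD>t$. As $z$ is very general, the triple $(z,Y,D)$ moves in a family in which $z$ sweeps out $Z$. Let $q$ be the multiplicity along $Y$ for the general member, so that $q\leqslant\mult_YD$. By \cite[Proposition 2.3]{EKL}, differentiating with respect to the parameters gives divisors that have multiplicity greater than $t-q$ at $z$ and do not contain $Y$. Since $Y\subseteq B_z(s)$, we get $t-q<s$. Therefore
\[
\mult_YD>t-s>a_{k+1}/2 ,
\]
which proves (1).

For suitable $m$, the members of $|mL|$ of multiplicity greater than $mt$ at $z$ have base locus $B_z(t)$. Near the generic point of $Y$ this locus is $Y$. Take the average of many general members, and scale it to be lc but not klt there. We get a divisor $\Q$-linearly equivalent to $\lambda L$, with $\lambda\leqslant 2d/a_{k+1}$, whose non klt locus near that point is $Y$. A tie break gives (2).

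Finally let $y\in Y$ be very general. Then $y$ is very general in $Z$, and $B_z(t)=Y$ near $y$. Since $t-s>s$, we have $B_y(s)\subseteq B_z(t)$. An irreducible curve $C$ through $y$ with $L\cdot C\leqslant s\mult_yC$ lies in $B_y(s)$, hence in $Y$. As $a_1<s$, this proves (3).
\end{proof}

\subsection{Adjunction}

\begin{lemma}\label{subadj}
Assume that $Z$ is klt. Let $Y$ be a center of cost $\lambda$, with normalization $Y^\nu$. Let $G$ be a reduced $\Q$-Cartier divisor on $Z$ that does not contain $Y$. Then
\[
K_{Y^\nu}+(G|_{Y^\nu})_{\mathrm{red}}\preceq (K_Z+G+\lambda L)|_{Y^\nu}.
\]
\end{lemma}
\begin{proof}
By \cite[Theorem 4.2]{HMX2}, there is $\Theta\geqslant0$ on $Y^\nu$ with $K_{Y^\nu}+\Theta\preceq(K_Z+\Phi)|_{Y^\nu}$. Birkar shows in \cite[Section 3]{Bir} that every component of $G|_{Y^\nu}$ has coefficient at least one in $\Theta+G|_{Y^\nu}$.
\end{proof}

The following lemma is the only place where the indices of lower dimension enter for pairs with a reduced boundary.

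\begin{lemma}\label{boundary}
Let $(W,B)$ be a log smooth standard pair of dimension $k$, with $M=K_W+B$ big. Let $G$ be a big effective $\Q$-divisor supported on $\lfloor B\rfloor$. Then $G$ has a component $E\not\subseteq\mathbf B_+(M)$ with the following properties.
\begin{enumerate}
\item There is a nef $\Q$-divisor $P$ on a resolution $p:W'\to W$ such that $p_*P\preceq M$ and, if $k\geqslant2$, $\epsilon(P|_{E'})\geqslant 1/R_{k-1}$. Here $E'$ is the strict transform of $E$.
\item $\eta(M,E)\leqslant R_{k-1}^{k-1}\vol(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $k=1$ is clear, so let $k\geqslant 2$. For a small ample $\Q$-divisor $A$ we have $\mathbf B_+(M)=\mathbf B_-(M-A)$, and $M-A$ has positive asymptotic order of vanishing along each divisor in this set \cite{ELMNP}. If it contained $\Supp G$, we would get $\vol(M-A-\delta G)=\vol(M-A)>0$ for small $\delta>0$. This is impossible, because $G$ is big. So some component $E$ of $G$ is not contained in $\mathbf B_+(M)$.

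Let $B'$ be obtained from $B$ by lowering every coefficient one, except that of $E$, to $1-1/e$. For $e\gg0$ we can write $K_W+B'\sim_\Q A'+G'$, with $A'$ ample, $G'\geqslant0$ and $E\not\subseteq\Supp G'$. The pair $(W,B')$ is plt, so for small $\delta$ the divisor $B'+\delta G'+\delta A'$ is $\Q$-linearly equivalent to a klt boundary. By \cite{BCHM}, $(W,B')$ therefore has a log canonical model $(W^c,B^c)$. It is plt, and $E$ is not contracted.

Adjunction to the image $E^c$ of $E$ gives a klt standard pair whose log canonical divisor is the ample divisor $(K_{W^c}+B^c)|_{E^c}$. Its Seshadri constant is at least $1/R_{k-1}$, by Lemma \ref{compare}. We get (1) by taking for $P$ the pullback of $K_{W^c}+B^c$.

The difference $p^*M-P$ is effective and does not contain $E'$. Hence the restricted volume satisfies $\vol_{W|E}(M)\geqslant R_{k-1}^{-(k-1)}$. Let $\eta=\eta(M,E)$. By \cite[Section 4]{LM}, the numbers $\vol_{W|E}(M-tE)/(k-1)!$ are the volumes of the parallel slices of an Okounkov body of $M$. By convexity,
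\[
\vol(M)\geqslant k\int_0^\eta(1-t/\eta)^{k-1}\vol_{W|E}(M)\,dt=\eta\vol_{W|E}(M).\qedhere
\]
\end{proof}

\subsection{Gauss maps}
We need the analogue for tori of a classical fact about subvarieties of abelian varieties. The Gauss map of a subvariety of a torus sends a smooth point to its tangent space, translated to the identity.

\begin{lemma}\label{gauss}
Let $V$ be a closed subvariety of a torus, over an uncountable algebraically closed field of characteristic zero. Let $S$ be the identity component of its stabilizer. Then the components of a very general fiber of the Gauss map of $V$ are orbits of $S$.
\end{lemma}
\begin{proof}
The Gauss map is constant on orbits. Let $F$ be the component of the fiber through a very general point $z$, and let $H$ be the smallest subtorus with $F\subseteq zH$. If some characters are multiplicatively independent on $F$ modulo constants, their logarithmic differentials are linearly independent on $F$, as one sees by taking residues. So every invariant one-form that vanishes on $F$ vanishes on $H$. An invariant form that vanishes on $T_zV$ vanishes on $F$, so $\operatorname{Lie}H\subseteq T_zV$. There are only countably many subtori, so this inclusion holds on a dense subset of $V$. Hence $H\subseteq S$.
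\end{proof}

\section{Tigers on the canonical cone}\label{cone}

We recall Demazure's construction; see \cite{Dem} and \cite[Section 9.3]{Kol2}. Let $N$ be a $\Q$-Cartier $\Q$-divisor on a normal projective variety $X$. Glue the relative spectra of
\[
\bigoplus_{i\geqslant0}\mathcal O_X(\lfloor iN\rfloor)t^i\qquad\text{and}\qquad\bigoplus_{i\leqslant0}\mathcal O_X(\lfloor iN\rfloor)t^i .
\]
The result is an equidimensional morphism $\pi:Z(N)\to X$, with disjoint $\Q$-Cartier sections $X_0$ and $X_\infty$. If $qN$ is Cartier, then $Z(N)$ is the normalization of the $\PP^1$-bundle $Z(qN)$ in $\C(X)(t)$. Let $e_\Gamma$ be the denominator of the coefficient of the prime divisor $\Gamma$ in $N$. Then $\pi$ has multiplicity $e_\Gamma$ over $\Gamma$, and
\begin{equation}\label{seifert}
\begin{gathered}
\dv t=X_0-X_\infty+\pi^*N,\\
K_{Z(N)}+X_0+X_\infty\sim\pi^*\Big(K_X+\sum_\Gamma\big(1-\tfrac1{e_\Gamma}\big)\Gamma\Big).
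\end{gathered}
\end{equation}

For the rest of this section, $(X,\Delta)$ is an $n$-dimensional klt standard pair with $N=K_X+\Delta$ ample, for a fixed choice of the divisor $K_X$. We put $Z=Z(N)$ and $L=X_\infty$. Then
\[
K_Z+X_0+X_\infty\sim\pi^*N\sim L-X_0 .
\]
In particular $K_Z\sim-2X_0$. The pair $(Z,X_0+X_\infty)$ is a finite crepant cover of a plt pair on $Z(qN)$, so $Z$ is klt. The divisor $L$ is semiample, and
\[
L^{n+1}=N^n,\qquad H^0(Z,jL)=\bigoplus_{i=0}^jH^0(X,\lfloor iN\rfloor)t^i .
\]
Let $a_1\leqslant\dots\leqslant a_{n+1}$ be the successive minima of $L$, and set $\hat a_k=\min\{a_k,1\}$.

\begin{lemma}\label{floor}
Let $W$ be a smooth projective variety and $h:W\to X$ a morphism that is generically finite onto its image. If the image contains a very general point, then $|K_W-\lfloor h^*N\rfloor|\neq\emptyset$.
\end{lemma}
\begin{proof}
Such morphisms fall into countably many smooth families $\mathcal W\to S$. After stratifying, we may assume that forming $\lfloor h^*N\rfloor$ commutes with restriction to the fibers. We may discard the families that do not dominate $X$, and by semicontinuity it suffices to treat a general member. Cutting $S$ by general hyperplanes, we may assume that $h:\mathcal W\to X$ is dominant and generically finite. As $(X,\Delta)$ is klt, every coefficient of $K_{\mathcal W}-h^*N$ is greater than $-1$. Thus $K_{\mathcal W}\geqslant\lfloor h^*N\rfloor$, and we restrict this to a general fiber.
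\end{proof}

\begin{proposition}\label{center}
Let $Y\subseteq Z$ be a center of cost $\lambda$ and dimension $k$, where $1\leqslant k\leqslant n$. Then
\[
\epsilon(L|_Y)\geqslant\frac1{(2\lambda+3)R_{k-1}} .
\]
\end{proposition}
\begin{proof}
We denote the pullbacks of $L$ and $X_0$ to models of $Y$ by the same letters. Let $B_Y$ be the reduced preimage of $X_0+X_\infty$ on $Y^\nu$. Lemma \ref{subadj} gives
\begin{equation}\label{upper}
K_{Y^\nu}+B_Y+X_0\preceq(\lambda+1)L .
\end{equation}
We claim that there are a resolution $p:W'\to Y^\nu$, a prime divisor $E'$ and a nef $\Q$-divisor $P$ on $W'$ such that:
\begin{enumerate}
\item[(a)] $p_*P\preceq K_{Y^\nu}+B_Y$.
\item[(b)] $\epsilon(P|_{E'})\geqslant1/R_{k-1}$, if $k\geqslant2$.
\item[(c)] $(\lambda+2)L$ is $\Q$-linearly equivalent to an effective divisor in which $E'$ has coefficient at least one.
\end{enumerate}
The only exception is when $Y$ is a fiber of $\pi$, and then $\epsilon(L|_Y)=1$.

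Assume the claim, and set $Q=P+(\lambda+2)L$. Let $C$ be an irreducible curve through a very general point $y$ of $E'$. Then $Q\cdot C\geqslant\mult_yC/R_{k-1}$, by (b) if $C\subseteq E'$ and by (c) otherwise. So $\epsilon(Q)\geqslant1/R_{k-1}$. By (a) and \eqref{upper} we have $p_*Q\preceq(2\lambda+3)L$, and Lemma \ref{compare} finishes the proof. We now prove the claim.

\textbf{Case 1: $Y$ is generically finite over its image in $X$.} Take a resolution $W\to Y^\nu$ on which the reduced preimage $B$ of $X_0+X_\infty$ has simple normal crossings. Let $B_\infty$ be the part of $B$ over $X_\infty$, and let $h:W\to X$ be the induced map. By Lemma \ref{floor} and \eqref{seifert}, we may choose $K_W$ so that $K_W\geqslant\lfloor L-X_0\rfloor$. Therefore
\[
K_W+B\geqslant L-X_0\sim h^*N\qquad\text{and}\qquad K_W+B+X_0\geqslant B_\infty .
\]
The first inequality shows that $K_W+B$ is big. Apply Lemma \ref{boundary} with $G=L$. We obtain a component $E$ of $B_\infty$ for which (a) and (b) hold.

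Since $E\not\subseteq\mathbf B_+(K_W+B)$, there is an effective $D_0\sim_\Q K_W+B+X_0$ that does not contain $E$. The effective divisor $D_1=K_W+B+X_0$ contains $E$ with coefficient at least one. Write $D_1-D_0=\frac1j\dv\varphi$, so that $\ord_E\varphi\geqslant j$.

By \eqref{upper} and the bigness of $L|_Y$, we can add one and the same effective divisor to the images of $D_0$ and $D_1$ on $Y^\nu$, so as to get effective divisors $D_0'$ and $D_1'$ that are $\Q$-linearly equivalent to $(\lambda+2)L$. They are $\Q$-Cartier, and they still differ by $\frac1j\dv\varphi$. So the pullback of $D_1'$ gives (c).

\textbf{Case 2: $F=\pi(Y)$ has dimension $k-1\geqslant1$.} Here $Y^\nu=Z(N|_{F^\nu})$. Let $F'\to F^\nu$ be a log resolution of $N|_{F^\nu}$, and let $h:F'\to X$ be the induced map. Put $\Delta'=\sum(1-1/e_\Gamma)\Gamma$, where the $e_\Gamma$ are now the denominators of $h^*N$. Then $\lfloor h^*N\rfloor+\Delta'\geqslant h^*N$. By Lemma \ref{floor}, $(F',\Delta')$ is a klt standard pair of general type.

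Let $P$ be the pullback, to a suitable resolution $W'$ of $Y^\nu$, of the log canonical divisor of the log canonical model of $(F',\Delta')$. Let $E'$ be the strict transform of $Y\cap X_\infty$, which is birational to $F$. Then (a) follows from \eqref{seifert} applied to $N|_{F^\nu}$. Property (b) follows from Lemma \ref{compare}, and (c) holds because $L\geqslant E'$.
\end{proof}

\begin{corollary}\label{minima}
For $1\leqslant k\leqslant n$ we have $\hat a_{k+1}\leqslant15n\,4^kR_{k-1}\,a_1$.
\end{corollary}
\begin{proof}
If $a_{k+1}\leqslant4a_k$, we use induction on $k$. Otherwise Lemma \ref{tigers} gives a center $Y$ of dimension $k$ with $\epsilon(L|_Y)=a_1$. Its cost satisfies
\[
2\lambda+3\leqslant 6(n+1)/a_{k+1}+3\leqslant15n/\hat a_{k+1},
\]
and we apply Proposition \ref{center}.
\end{proof}

Next we return from the cone to $X$. For an arbitrary ample $\Q$-divisor this would not be possible without a large loss. For instance, a weighted projective line with large coprime weights $b,c$ has degree $1/bc$, while its ring is generated in degrees $b$ and $c$. It is here that general type is needed.

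\begin{proposition}\label{descend}
We have $\epsilon(N)\geqslant\hat a_1/(100n^3)$.
\end{proposition}
\begin{proof}
Choose an integer $m$ with $2(n+1)/a_1<m\leqslant5n/\hat a_1$. Since $K_Z\sim-2X_0$, Lemma \ref{birational} shows that $|mL|$ is birational. So $\C(Z)$ is generated by finitely many elements $x=ft^w$, with $0\neq f\in H^0(X,\lfloor wN\rfloor)$ and $1\leqslant w\leqslant m$. Each of them has an effective divisor $D_x=\dv f+wN$ on $X$. We will use them to construct a generically finite linear series on $X$.

\textbf{Step 1.} The Laurent monomials of degree zero in the generators map $X$ birationally onto a subvariety $V$ of a torus $T$. Any $n+1$ generators $x_0,\dots,x_n$, of degrees $w_0,\dots,w_n$, give an $n$-form
\[
d\log u_1\wedge\dots\wedge d\log u_n,\qquad u_i=x_i^{w_0}/x_0^{w_i}.
\]
These forms span the restrictions to $V$ of the invariant $n$-forms of $T$, so they define the Gauss map of $V$.

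Let $S$ be the identity component of the stabilizer of $V$, and let $s=\dim S$. Splitting $T$, we write $V=S\times V'$, and we put $\mathbb K=\C(V')$. By Lemma \ref{gauss}, we can choose nonzero forms $\omega_0,\dots,\omega_{n-s}$ as above such that the ratios $\omega_i/\omega_0$, $i\geqslant1$, are a transcendence basis of $\mathbb K$. From now on $u_1,\dots,u_n$ are the functions that define $\omega_0$.

At most $(n+1)^2$ generators occur in the $\omega_i$. Let $D$ be the union of the supports of their divisors $D_x$, so that $\omega_i\in H^0(X,K_X+D)$. Let $D'$ be the union of $D$ and the support of $\dv\omega_0+D$. Let $\Delta'$ be the part of $\Delta$ whose components are not in $D'$.

The coefficient of a prime divisor $\Gamma$ in $D_x$ lies in $\frac1{e_\Gamma}\Z$, and its coefficient in $\Delta$ is $1-1/e_\Gamma$. Hence $D+\Delta'\leqslant\Delta+\sum D_x$. It follows that
\begin{equation}\label{cheap}
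K_X+D'+\Delta'\preceq2(K_X+D+\Delta')\preceq2\big(1+(n+1)^2m\big)N\preceq10n^2mN .
\end{equation}

\textbf{Step 2.} Let $U=X_{\mathrm{reg}}\setminus D'$ and $U^\circ=U\setminus\Supp\Delta$. The map $(u_1,\dots,u_n):U\to\Gm^n$ is \'etale. So the induced homomorphism $S\to\Gm^n$ has finite kernel. Call its image $\bar S$, and let $U_\xi$ be the generic fiber of the smooth morphism $\psi:U\to\Gm^n/\bar S$.

The field $\mathbb K$ is algebraic over the function field of the base of $\psi$, so its elements are regular on $U_\xi$. Every character of $T$ has a power that is the product of a monomial in the $u_i$ and an element of $\mathbb K^*$. Hence every character is a unit on $U_\xi$. We get a morphism $U_\xi\to S_{\mathbb K}$ which is birational and quasi-finite. By Zariski's main theorem it is an open immersion.

Let $g\in\mathbb K[S]$ be an equation of the divisorial part of the complement of $U^\circ_\xi$ in $S_{\mathbb K}$. We claim that $g$ is not semi-invariant under any one-dimensional subtorus of $S$. Otherwise the general orbit of that subtorus would miss $\{g=0\}$. It would also miss the rest of the complement, which has codimension at least two. Then $U^\circ$ would be covered by copies of $\Gm$. This is impossible: $U^\circ$ is of log general type, because $(X,\Delta)$ is lc and $N$ is big.

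Let $\partial_1,\dots,\partial_s$ be a basis of the invariant vector fields of $S$. The functions $\partial_jg/g$ define the Gauss map of the graph of $g$ in $S\times\Gm$. This graph has finite stabilizer by the claim. By Lemma \ref{gauss}, applied over $\overline{\mathbb K}$, the functions $\partial_jg/g$ are algebraically independent over $\mathbb K$.

\textbf{Step 3.} The $\partial_j$ are pullbacks of invariant vector fields on $\Gm^n$ that are tangent to $\bar S$. So they are regular on $U$, and tangent to every divisor that is vertical for $\psi$. The divisor of $g$ on $U^\circ$ is vertical, and therefore $\partial_jg/g$ is regular on $U^\circ$. Moreover
\[
(\partial_jg/g)\,\omega_0=d\log g\wedge\iota_{\partial_j}\omega_0
\]
is a constant linear combination of wedge products of logarithmic differentials, so it has at most simple poles along any divisor.

Since $\lceil\Delta'\rceil\leqslant2\Delta'$, the bicanonical forms
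\[
\omega_0\omega_i\quad(0\leqslant i\leqslant n-s),\qquad(\partial_jg/g)\,\omega_0^2\quad(1\leqslant j\leqslant s)
\]
are sections of $\lfloor2(K_X+D'+\Delta')\rfloor$. Their ratios generate a field of transcendence degree $n$. By \eqref{cheap} and Lemma \ref{compare}, we get $\epsilon(N)\geqslant1/(20n^2m)\geqslant\hat a_1/(100n^3)$.
\end{proof}

\section{Applications to the growth of stability indices}

\subsection{The recursion}

\begin{proof}[Proof of Theorem \ref{thm3}]
We use induction on $n$, and keep the notation of Section \ref{cone}. Suppose first that $a_{n+1}\leqslant1$. Proposition \ref{descend}, inequality \eqref{minkowski} and Corollary \ref{minima} give
\[
\Big(\frac{a_1}{100n^3}\Big)^n\leqslant\epsilon(N)^n\leqslant N^n\leqslant(n+1)!\,a_1^{n+1}\prod_{k=1}^n\big(15n\,4^kR_{k-1}\big).
\]
The exponents of $a_1$ on the two sides differ by one, so
\[
1/\hat a_1\leqslant(n+1)!\,(1500n^4)^n\,2^{n(n+1)}\,\Pi_{n-1}.
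\]
If $a_{n+1}>1$, the same bound follows directly from the case $k=n$ of Corollary \ref{minima}. By Lemma \ref{birational} and Proposition \ref{descend}, the index of $(X,\Delta)$ is at most $202n^4/\hat a_1\leqslant2^{22n^2}\Pi_{n-1}$.

It follows that $\log_2\Pi_n\leqslant2\log_2\Pi_{n-1}+22n^2$. Hence $2^{-n}\log_2\Pi_n\leqslant22\sum_{j\geqslant1}j^2/2^j=132$.
\end{proof}

We measure the failure of equality in the recursion by
\[
\Lambda_n=2^{22n^2}\Pi_{n-1}/R_n\geqslant1 .
\]

\begin{corollary}\label{limit}
There is $\gamma>0$ such that $2^{-n}\log R_n\to\gamma$ and $2^{-n}\log\Pi_n\to2\gamma$. Moreover $\liminf n2^{-n}\log\Lambda_n=0$.
\end{corollary}
\begin{proof}
We have
\[
\frac{\log\Pi_n}{2^n}=\sum_{j=1}^n\frac{22j^2\log2}{2^j}-\sum_{j=1}^n\frac{\log\Lambda_j}{2^j}.
\]
The left hand side is nonnegative and the first sum converges. So the second sum, whose terms are nonnegative, converges too. This gives the last statement, and shows that $2^{-n}\log\Pi_n$ has a limit $2\gamma$. Since $R_n=\Pi_n/\Pi_{n-1}$, we get $2^{-n}\log R_n\to\gamma$. Finally $V_n\geqslant R_n^{-n}$, so the pair \eqref{kollar} shows that $R_n\geqslant s_{n+2}-1$. Hence $\gamma>0$.
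\end{proof}

\subsection{Extremal pairs}
We call a log smooth standard pair $(W,B)$ \emph{cyclic} if there are a rational function $c$ and a positive integer $w$ such that $\frac1w\dv c-B$ has integer coefficients outside $\lfloor B\rfloor$.

\begin{proposition}\label{extremal}
There is an absolute constant $C$ with the following property. For every large $n$ there are an $n$-dimensional cyclic pair $(W,B)$ of general type and a component $E$ of $\lfloor B\rfloor$ such that
\[
\eta(K_W+B,E)\leqslant2^{Cn^3}\Lambda_n^{n+1}/R_{n-1}.
\]
\end{proposition}
\begin{proof}
We write $\alpha\lesssim\beta$ if $\alpha\leqslant2^{O(n^2)}\beta$. Let $(X,\Delta)$ be a klt standard pair of index $R_n$ with $N=K_X+\Delta$ ample, and use the notation of Section \ref{cone}.

\textbf{Step 1.} By Lemma \ref{birational} and Proposition \ref{descend}, we have $\hat a_1\leqslant200n^4/(R_n-2)$. Corollaries \ref{minima} and \ref{limit} then show that $a_{n+1}<1$ for large $n$. As in the proof of Theorem \ref{thm3},
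\begin{equation}\label{chain}
a_1^n\lesssim N^n\lesssim a_{n+1}\,a_1^n\,\Pi_{n-2}\lesssim a_1^{n+1}\Pi_{n-1}\lesssim\Lambda_nR_n^{-n}.
\end{equation}
In particular $1/a_{n+1}\lesssim\Pi_{n-2}$. On the other hand $a_n\lesssim R_{n-2}/R_n$. By Corollary \ref{limit} we have $\Pi_{n-2}R_{n-2}=R_n^{3/4+o(1)}$, so $a_{n+1}>4a_n$ for large $n$.

By Lemma \ref{tigers}(1), there are a prime divisor $Y\subset Z$ through a very general point, a positive rational number
\[
\mu\leqslant3/a_{n+1}\lesssim\Pi_{n-2},
\]
a positive integer $j$, and a nonzero section $f=\sum f_it^i\in H^0(Z,j\mu L)$ that vanishes to order at least $j$ along $Y$.

We claim that $Y$ dominates $X$. Suppose instead that $Y$ lies over a prime divisor $\Gamma$. Then every $f_i$ vanishes to order at least $j$ along $\Gamma$, so $\Gamma\preceq\mu N$. As $\Gamma$ contains a very general point, \eqref{chain} gives
\[
a_1^{n-1}\lesssim\epsilon(N)^{n-1}\leqslant N^{n-1}\cdot\Gamma\leqslant\mu N^n\lesssim a_1^n\Pi_{n-2}.
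\]
Then $R_n\lesssim\Pi_{n-2}$, which is false for large $n$.

\textbf{Step 2.} Let $\varphi=t^w+\dots+c\in\C(X)[t]$ be the monic irreducible equation of $Y$ on the generic fiber of $\pi$. Then $w\geqslant1$, $c\neq0$, and $\varphi^j$ divides $f$. For a prime divisor $\Gamma$ on $X$, consider the Gauss valuation
\[
v_\Gamma\Big(\sum g_it^i\Big)=\min_i\{\ord_\Gamma g_i+i\mult_\Gamma N\}\in\tfrac1{e_\Gamma}\Z .
\]
For a nonzero polynomial $g$ in $t$, let $g^+$ and $g^-$ be its terms of highest and lowest degree, and set
\[
D^\pm(g)=\sum_\Gamma\big(v_\Gamma(g^\pm)-v_\Gamma(g)\big)\Gamma .
\]
These divisors are effective, and $D^\pm(gg')=D^\pm(g)+D^\pm(g')$.

All the $v_\Gamma(f)$ are nonnegative. So each of $D^\pm(f)$ is at most $\dv f_i+iN$ for some $i\leqslant j\mu$. Writing $D^\pm=D^\pm(\varphi)$, we obtain
\begin{equation}\label{ends}
D^\pm\preceq\mu N\qquad\text{and}\qquad D^+-D^-=wN-\dv c .
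\end{equation}

\textbf{Step 3.} Let $\Sigma=\Supp(D^++D^-)$, and let $p:W\to X$ be a log resolution of $(X,\Delta+\Sigma)$. Let $B$ have coefficient one on the exceptional divisors and on the strict transform of $\Sigma$, and let it agree with $\Delta$ elsewhere. Then $K_W+B\geqslant p^*N$ is big. By \eqref{ends}, the pair $(W,B)$ is cyclic, and the positive part of $p^*(D^+-D^-)$ is a big divisor supported on $\lfloor B\rfloor$.

The coefficients of $D^\pm$ lie in $\frac1{e_\Gamma}\Z$, so
\[
p_*(K_W+B)\leqslant N+D^++D^-\preceq(1+2\mu)N .
\]
By Lemma \ref{boundary}(2) and \eqref{chain}, some component $E$ of $\lfloor B\rfloor$ satisfies
\[
\eta(K_W+B,E)\leqslant R_{n-1}^{n-1}(1+2\mu)^nN^n\leqslant2^{O(n^3)}\frac{\Lambda_n}{R_{n-1}}\Big(\frac{\Pi_{n-1}}{R_n}\Big)^n .
\]
Since $\Pi_{n-1}/R_n\leqslant\Lambda_n$, we are done.
\end{proof}

\subsection{Open varieties of small volume}
The next construction combines the greedy choice behind \eqref{kollar} with blow ups of strata of a hyperplane arrangement, which were used for surfaces in \cite{AL}.

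\begin{proposition}\label{tail}
Let $(W,B)$ be a $k$-dimensional cyclic pair of general type. Let $E$ be a component of $\lfloor B\rfloor$ with $\eta=\eta(K_W+B,E)\leqslant1/4$. Then
\[
\liminf_{n\to\infty}\frac{\log(1/\bar v_n)}{n2^n}\geqslant\frac1{2^{k-1}}\log\frac1{2\eta}.
\]
\end{proposition}
\begin{proof}
Let $M=K_W+B$, and let $c$ and $w$ be as in the definition of a cyclic pair. For each $d\geqslant2$ we construct an example of dimension $k+d$. Put $1'=2$, and $i'=1$ for $2\leqslant i\leqslant d+1$.

\textbf{Step 1.} We choose positive integers $e_1,\dots,e_{d+1}$, with $w$ dividing $e_{d+1}$, such that the solution of the system
\[
e_i\beta_i+\beta_{i'}=1\qquad(1\leqslant i\leqslant d+1)
\]
is positive and $\theta=\eta-\sum\beta_i$ satisfies
\begin{equation}\label{theta}
0<2\theta\leqslant w(2\eta)^{2^{d+1}}.
\end{equation}

We use the following observation. Let $\kappa\geqslant1/2$ and $x>0$, and let $q$ be the least element greater than $\kappa/x$ of a given coset of $u\Z$ in $\mathbb R$. Then $q\leqslant\kappa/x+u$, and so $0<x-\kappa/q\leqslant2ux^2$.

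Solving the system gives
\[
\sum_i\beta_i=\frac1{e_1}+\frac{(1-1/e_1)^2}{e_2-1/e_1}+\sum_{i\geqslant3}\frac{1-\beta_1}{e_i},
\]
where $\beta_1\leqslant1/e_1$ depends only on $e_1$ and $e_2$. Subtract the $d+1$ terms on the right from $\eta$ one at a time, choosing each $e_i$ by the observation. Take $u=w$ at the last step and $u=1$ at the others. All the numerators are at least $1/2$, because $e_1>4$. After $i\leqslant d$ steps, twice the remainder is at most $(2\eta)^{2^i}$. The last step gives \eqref{theta}. Note also that $1/e_i\leqslant2\beta_i$, so $\sum1/e_i\leqslant1/2$.

\textbf{Step 2.} Let $H_i=\{\ell_i=0\}$, for $0\leqslant i\leqslant d+1$, be general hyperplanes in $\PP^d$. On $V=W\times\PP^d$ take the boundary $B_V=B+\sum H_i$, where we omit the pullbacks. Then $K_V+B_V\sim M+\mathcal O(1)$.

Let $v_0$ be the monomial valuation with weights $(1,1)$ along $(E,H_0)$. For $i\geqslant1$, let $v_i$ be the one with weights $(e_i,1)$ along $(H_i,H_{i'})$. The weights are coprime, so $v_i=\ord_{F_i}$ for distinct log canonical places $F_i$ of $(V,B_V)$. Extract them by a sequence $p:V'\to V$ of blow ups of strata of the reduced part of the boundary, and define $\Theta$ by
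\[
K_{V'}+\Theta=p^*(K_V+B_V)-\sum_{i=0}^{d+1}F_i .
\]
Then $(V',\Theta)$ is a log smooth standard pair. For divisible $j$, the sections of $j(K_{V'}+\Theta)$ are the elements $\sigma\in H^0(W,jM)\otimes H^0(\PP^d,\mathcal O(j))$ with $v_i(\sigma)\geqslant j$ for all $i$.

Choose a rational number $\eta'$ with $\sum\beta_i<\eta'<\eta$. The conditions on $\sigma$ hold for every product of a section of $j(M-\eta'E)$, the form $\ell_0^{j(1-\eta')}\prod_{i\geqslant1}\ell_i^{j\beta_i}$, and an arbitrary form of degree $j(\eta'-\sum\beta_i)$. So $K_{V'}+\Theta$ is big.

\textbf{Step 3.} We bound its volume. Let $\sigma\neq0$ be a section as above. Write $\sigma=\sigma'\prod_{i\geqslant0}\ell_i^{jb_i}$, where no $\ell_i$ divides $\sigma'$. Then $\sigma'$ has degree $j\delta$ along $\PP^d$, where $\delta=1-\sum_{i\geqslant0}b_i\geqslant0$.

The restriction of $\sigma'$ to $H_0$ vanishes along $E$ to order at most $j\eta$. For $i\geqslant1$, its restriction to $H_i$ vanishes along $H_{i'}$ to order at most $j\delta$. The conditions $v_i(\sigma)\geqslant j$ therefore imply
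\[
b_0+\eta\geqslant1\qquad\text{and}\qquad e_ib_i+b_{i'}+\delta\geqslant1\quad(i\geqslant1).
\]
For $i\geqslant1$ put $y_i=b_i-\beta_i$, and let $y=\delta+\sum\max\{y_i,0\}$. The first inequality gives $\delta+\sum y_i\leqslant\theta$, and the others give $y_i\geqslant-y/e_i$. Hence $y\leqslant\theta+y/2$, that is, $y\leqslant2\theta$.

We conclude that $b_0\geqslant1-\eta$ and $b_i\geqslant\beta_i-2\theta/e_i$ for every section. These lower bounds add up to at least $1-2\theta$. So all sections are divisible by a fixed form of degree at least $j(1-2\theta)$, and
\[
\vol(K_{V'}+\Theta)\leqslant\binom{k+d}{k}\vol(M)\,(2\theta)^d .
\]

\textbf{Step 4.} It remains to remove the fractional coefficients, all of which come from $B$. Let $c'=c\cdot(\ell_{d+1}/\ell_0)^{\ord_Ec}$. Then $v_i(c')=0$ for $0\leqslant i\leqslant d$, and $v_{d+1}(c')$ is a multiple of $e_{d+1}$, hence of $w$. So $\frac1w\dv c'-\Theta$ has integer coefficients outside $\lfloor\Theta\rfloor$.

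Let $\tau:\widetilde V\to V'$ be the normalization of $V'$ in the field obtained by adjoining a $w$-th root of $c'$. Outside $\lfloor\Theta\rfloor$, its ramification index over a divisor of coefficient $1-1/e$ in $\Theta$ is exactly $e$. Thus $\tau^*(K_{V'}+\Theta)=K_{\widetilde V}+\widetilde B$, where $\widetilde B$ is reduced and $(\widetilde V,\widetilde B)$ is lc.

On a log resolution, add all the exceptional divisors to the strict transform of $\widetilde B$. This does not change the volume, and the complement of the boundary is a smooth variety of log general type. Since $\deg\tau\leqslant w$, we get from \eqref{theta}
\[
\bar v_{k+d}\leqslant w^{d+1}\,2^{k+d}\vol(M)\,(2\eta)^{d2^{d+1}}.
\]
Letting $d\to\infty$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\gamma$ be as in Corollary \ref{limit}. A divisor that defines a birational map has volume at least one. Therefore
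\[
1/\bar v_n\leqslant\bar r_n^{\,n}\leqslant R_n^n\qquad\text{and}\qquad1/\bar v_n\leqslant1/V_n\leqslant R_n^n .
\]
So it suffices to show that $\liminf\log(1/\bar v_n)/(n2^n)\geqslant\gamma$.

By Corollary \ref{limit}, there is a sequence of dimensions $k\to\infty$ along which $k2^{-k}\log\Lambda_k\to0$. Let $\eta_k$ be the thresholds given by Proposition \ref{extremal}. Along this sequence,
\[
\frac1{2^{k-1}}\log\frac1{2\eta_k}\geqslant\frac{\log R_{k-1}-(k+1)\log\Lambda_k-O(k^3)}{2^{k-1}}\longrightarrow\gamma .
\]
In particular $\eta_k\leqslant1/4$ for large $k$ in the sequence, and Proposition \ref{tail} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorem \ref{thm2}, $\log\bar r_n=(\gamma+o(1))2^n$ with $\gamma>0$. Hence $\log\bar r_{n+1}/\log\bar r_n\to2$. Also $\bar r_{n+1}/\bar r_n=\exp((\gamma+o(1))2^n)$, which exceeds $n+3$ for large $n$.
\end{proof}

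\begin{thebibliography}{ELMNP}

\bibitem[AL]{AL} V. Alexeev and W. Liu, \emph{Open surfaces of small volume}, Algebr. Geom. 6 (2019).

\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020); arXiv:1901.09341.

\bibitem[Bir]{Bir} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. M$^{\text c}$Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CL]{CL} M. Chen and H. Liu, \emph{A lifting principle for canonical stability indices of varieties of general type}, arXiv:2310.00651.

\bibitem[Dem]{Dem} M. Demazure, \emph{Anneaux gradu\'es normaux}, in: Introduction \`a la th\'eorie des singularit\'es II, Hermann, 1988.

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

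\bibitem[ELMNP]{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye and M. Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier 56 (2006).

\bibitem[ETW]{ETW} L. Esser, B. Totaro and C. Wang, \emph{Varieties of general type with doubly exponential asymptotics}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[HM]{HM} C. Hacon and J. M$^{\text c}$Kernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

\bibitem[HMX1]{HMX1} C. Hacon, J. M$^{\text c}$Kernan and C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem[HMX2]{HMX2} C. Hacon, J. M$^{\text c}$Kernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem[Hen]{Hen} D. Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. 105 (1983).

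\bibitem[Kol1]{Kol1} J. Koll\'ar, \emph{Log surfaces of general type; some conjectures}, Contemp. Math. 162 (1994).

\bibitem[Kol2]{Kol2} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Lac]{Lac} J. Lacini, \emph{Boundedness of fibers for pluricanonical maps of varieties of general type}, arXiv preprint, June 2020.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LM]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Pik]{Pik} O. Pikhurko, \emph{Lattice points in lattice polytopes}, Mathematika 48 (2001).

\bibitem[Tak]{Tak} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).

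\bibitem[Tot]{Tot} B. Totaro, \emph{Klt varieties of conjecturally minimal volume}, arXiv:2210.11354.

\bibitem[TW]{TW} B. Totaro and C. Wang, \emph{Klt varieties of general type with small volume}, arXiv:2104.12200.

\bibitem[Tsu]{Tsu} H. Tsuji, \emph{Pluricanonical systems of projective varieties of general type I, II}, Osaka J. Math. 43 (2006) and 44 (2007).

\end{thebibliography}

\end{document}
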